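\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{question}[theo]{Question}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}

\title{Powers of divisors on very general Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
We study the powers of divisors $D\in\Pic^0(J)$ in the rational Chow ring of the Jacobian $J$ of a very general curve of genus $g$. We show that for $g\geq4$, the relation $D^2=0$ forces $D$ to be torsion. This was proved by Voisin for $g=4$ and expected by her in higher genus. More generally, we show that $D^k\neq0$ for every non-torsion $D$ as soon as $g\geq7k-4$, which is the correct order of growth. We also prove that for any two distinct points $p,q$ of a very general curve, the $k$-th exterior power of the zero-cycle $p-q$ is nonzero for $k\leq g-14$.
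\end{abstract}

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g$, with Jacobian $J$. We identify $\Pic^0(J)$ with $\Pic^0(C)$, and all Chow groups are taken with rational coefficients. Every $D\in\Pic^0(J)$ satisfies $D^{g+1}=0$. The question studied here is how much earlier the powers of a non-torsion divisor can vanish. Voisin proved in \cite[Theorem 1.2]{V26} that if $C$ is very general of genus $4$, then $D^2=0$ only for torsion $D$, and she stated in \cite[Remark 1.4]{V26} the expectation that this holds for all $g\geq4$. Our main result confirms this and extends it to all powers.

\begin{theo}\label{main}
Let $J$ be the Jacobian of a very general curve of genus $g$, and let $D\in\Pic^0(J)$ be any non-torsion divisor.

(i) If $g\geq4$, then $D^2\neq0$ in $\CH^2(J)$.

(ii) If $g\geq7k-4$, then $D^k\neq0$ in $\CH^k(J)$.
\end{theo}

The divisor $D$ is allowed to depend on $C$ in an arbitrary way. This distinguishes Theorem \ref{main} from the nonvanishing theorems for particular tautological cycles, such as those of Green--Griffiths \cite{GG} and Yin \cite{Yin}.

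For an arbitrary abelian variety $A$, it is proved in \cite[Theorem 0.8]{V18} that the set of $D\in\Pic^0(A)$ with $D^k=0$ has dimension at most $k-1$, and that it is countable if $A$ is very general of dimension at least $2k-1$. For $k=2$ and $A$ very general of dimension at least $4$, it consists of the torsion points \cite{V26}. The last two statements do not apply to Jacobians of genus at least $4$. To our knowledge, the only case of Theorem \ref{main} known before with $k\geq 2$ is $(g,k)=(4,2)$.

The theorem can be translated in terms of zero-cycles. Write $\{x\}$ for the class of a point $x\in J$, and $D_x\in\Pic^0(J)$ for the divisor attached to $x$ by the principal polarization. By \cite[Lemma 0.7 and Proposition 0.9]{V18},
\begin{equation}\label{orbit}
\{x_1\}+\ldots+\{x_k\}=k\{0\}\ \text{ in }\CH_0(J)\quad\Longrightarrow\quad D_{x_i}^k=0\ \text{ for all } i.
\end{equation}
As torsion points have class $\{0\}$ in $\CH_0(J)$, we get:

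\begin{coro}
Let $J$ be a very general Jacobian of genus $g\geq7k-4$, or of genus $g\geq4$ if $k=2$. Then $\{x_1\}+\ldots+\{x_k\}=k\{0\}$ in $\CH_0(J)$ if and only if all the $x_i$ are torsion points.
\end{coro}

\begin{rema}{\rm
The linear growth in Theorem \ref{main}, (ii) cannot be improved. If $w$ is a Weierstrass point of $C$, any $p\in C$ lies in a member of $|gw|$, so that $D=p-w$ satisfies $D^g=0$ by (\ref{orbit}). We do not claim that the constant $7$ is optimal.}
\end{rema}

We will work on the powers of the curve. For $D\in\Pic^0(C)$, put
$$D^{\times k}:=pr_1^*D\cdots pr_k^*D\in\CH_0(C^k).$$
The Abel--Jacobi map $C^k\rightarrow J$ pulls back $D$ to $\sum_ipr_i^*D$, hence $D^k$ to $k!\,D^{\times k}$. Thus $D^k=0$ implies $D^{\times k}=0$. Theorem \ref{main} is the combination of the following two statements, which are proved by different methods.

\begin{theo}\label{support}
Let $k\geq2$ and let $C$ be a very general curve of genus $g\geq2k$. If $D\in\Pic^0(C)$ satisfies $D^{\times k}=0$, then a positive multiple of $D$ is linearly equivalent to a divisor supported on at most $k-1$ points.
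\end{theo}

\begin{theo}\label{few}
Let $C$ be a very general curve of genus $g\geq k+6s+2$. If $D$ is a divisor of degree $0$ supported on $s$ points, whose class is not torsion, then $D^{\times k}\neq0$.
\end{theo}

Indeed, a divisor of degree $0$ supported on one point is zero, so Theorem \ref{support} with $k=2$ gives (i). Statement (ii) is trivial for $k=1$, and for $k\geq2$ it follows by applying Theorem \ref{few}, with $s\leq k-1$, to the multiple of $D$ provided by Theorem \ref{support}.

On a very general curve of genus $g\geq3$, the difference of two distinct points is never torsion, because covers of $\mathbb{P}^1$ of genus $g$ with two points of total ramification depend on at most $2g-1$ parameters. Theorem \ref{few} therefore has the following consequence, which is optimal up to the value of the additive constant.

\begin{coro}
If $C$ is very general of genus $g$, then $(p-q)^{\times k}\neq0$ for all pairs of distinct points $p,q\in C$ and all $1\leq k\leq g-14$.
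\end{coro}

The proof of Theorem \ref{support} occupies Sections \ref{secinf} and \ref{secper}. We evaluate the infinitesimal invariant of $D^{\times k}$, in the sense of \cite{V94}, on Schiffer variations, as is done for normal functions in \cite{Gri} and \cite{CP}. Its vanishing produces a meromorphic form whose periods vary very little with the curve, and we conclude with an Ax--Schanuel theorem from \cite{BCFN}. The idea of following infinitesimal invariants by Ax--Schanuel comes from \cite{V26}, where the Ax--Schanuel step is credited to Baldi.

For $k\geq3$ this method cannot give Theorem \ref{main}, because the constraint it provides is satisfied by every divisor supported on fewer than $k$ points (Remark \ref{blind}). These divisors are treated in Section \ref{secfew}. Using the stable cohomology of moduli spaces of curves, we show that the points in the support of $D$, however they depend on $C$, can be specialized so as to lie at the two ends of a chain of elliptic curves chosen in advance.

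\section{The infinitesimal invariant}\label{secinf}

\subsection{Reduction to families}

By a \emph{generic family} we mean a smooth projective family $\pi:\cC\rightarrow S$ of curves of genus $g\geq3$ over an irreducible variety, such that the classifying map to the stack $\cM_g$ is \'etale. Thus $\Omega_{S,t}=H^0(C_t,2K)$ for $t\in S$. To \emph{shrink} $S$ is to replace it by an irreducible variety \'etale over it. We write $\cC^k$ for the fibre power over $S$. We consider relative divisors
$$\cD=\sum_in_iq_i,\qquad n_i\in\mathbb{Z},\quad\sum_in_i=0,$$
where the $q_i$ are disjoint sections, and we assume that
\begin{equation}\label{hyp}
\cD^{\times k}=0\ \text{ in }\CH^k(\cC^k).
\end{equation}

\begin{lemm}\label{reduction}
Theorems \ref{support} and \ref{few} follow respectively from the two statements below, for all generic families and all $\cD$ satisfying (\ref{hyp}).

(a) If $g\geq2k\geq4$, then after shrinking $S$, a positive multiple of $\cD$ is fibrewise linearly equivalent to a combination of at most $k-1$ sections.

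(b) If $\cD$ involves $s$ sections and $g\geq k+6s+2$, then $\cD$ defines a torsion section of the relative Jacobian.
\end{lemm}

\begin{proof}
In the relative Jacobian of a generic family with a section, the condition $D^{\times k}=0$ defines a countable union of closed subvarieties. The conclusion of Theorem \ref{support} also defines such a union, say $\bigcup_\alpha Y_\alpha$. If the theorem fails, one of the subvarieties in the first union dominates the base and lies in no $Y_\alpha$. Through a very general point of it we can choose a locally closed subvariety $S$ which is \'etale over the base, and this $S$ lies in no $Y_\alpha$. After shrinking $S$, the tautological class is represented by a divisor $\cD$ as above, with $\cD_t^{\times k}=0$ for all $t$. By the Bloch--Srinivas principle \cite[Theorem 10.19]{Vbook}, (\ref{hyp}) holds after shrinking again. This contradicts (a).

For Theorem \ref{few} one argues in the same way, for each of the countably many choices of the $n_i$, in the complement of the diagonals of $\cC^s$.
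\end{proof}

\subsection{Evaluation on Schiffer variations}\label{secschiffer}

Let $\Sigma$ be a union of disjoint sections containing the $q_i$. Fix $t\in S$ and put $C=C_t$. The transpose of the Kodaira--Spencer map $T_{S,t}\rightarrow H^1(C,T_C(-\Sigma))$ of the pointed family is a linear map
$$\Pi:H^0(C,2K+\Sigma)\rightarrow\Omega_{S,t}=H^0(C,2K).$$
It is the identity on $H^0(C,2K)$, and it is compatible with enlarging $\Sigma$.

We will use its Dolbeault description. Given $\xi\in T_{S,t}$, restrict the family to a disc with coordinate $\tau$ such that $\xi=\partial/\partial\tau$. Near each section of $\Sigma$, choose coordinates $(\tau,z)$ in which the section is $z=0$. Choose a $C^\infty$ vector field $v$ of type $(1,0)$ which lifts $\partial/\partial\tau$, and which is equal to $\partial/\partial\tau$ in these coordinates near $\Sigma$. Then
\begin{equation}\label{KS}
\langle\Pi(\phi),\xi\rangle\doteq\int_C\phi\,\overline\partial v,
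\end{equation}
where $\doteq$ denotes equality up to a nonzero universal constant.

After shrinking $S$, there is a relative $1$-form $\eta$ with simple poles along the $q_i$, of residues $n_i$, and no other poles. We define
$$\delta:H^0(C,K)\rightarrow H^0(C,2K),\qquad\delta(\omega)=\Pi(\eta\omega).$$
As $t$ varies, this is a morphism of algebraic vector bundles on $S$.

\begin{prop}\label{schiffer}
Assume (\ref{hyp}). Then for any $t\in S$ and $x_1,\ldots,x_k\in C_t$, the map
$$H^0(C_t,K)\rightarrow\bigoplus_{i=1}^k(K\oplus2K)_{|x_i},\qquad\omega\mapsto\big(\omega(x_i),\delta(\omega)(x_i)\big)_i$$
is not surjective.
\end{prop}

\begin{proof}
Let $\xi_i\in T_{S,t}=H^0(C,2K)^*$ be evaluation at $x_i$, for some trivialization of the fibre. If the map is surjective, there are forms $\omega_1,\ldots,\omega_k$ vanishing at all the $x_i$ such that
\begin{equation}\label{det}
\det\big(\langle\delta(\omega_j),\xi_i\rangle\big)\neq0.
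\end{equation}
In particular the $\xi_i$ span a space $\Xi$ of dimension $k$. Let $\mathcal{E}$ be the quotient of $\Omega_{\cC|C}$ by $\Xi^\perp\otimes\mathcal{O}_C$. It fits into an exact sequence
$$0\rightarrow\Xi^*\otimes\mathcal{O}_C\rightarrow\mathcal{E}\rightarrow K\rightarrow0.$$
Since $\omega_j(x_i)=0$, we have $\xi_i\cdot\omega_j=0$ in $H^1(C,\mathcal{O}_C)$. Hence $\omega_j$ lifts to $\widetilde\omega_j\in H^0(C,\mathcal{E})$. Put
$$\ell_j:=\sum_in_i\,q_i^*\widetilde\omega_j\in\Xi^*.$$
For $\xi\in\Xi$ and $v$ as above, the function $h=\widetilde\omega_j(v)$ on $C$ satisfies $\overline\partial h=\omega_j(\overline\partial v)$. As $v$ is tangent to the sections, $h(q_i(t))=\langle q_i^*\widetilde\omega_j,\xi\rangle$. By (\ref{KS}) and Stokes' formula,
$$\langle\delta(\omega_j),\xi\rangle\doteq\int_C\overline\partial h\wedge\eta\doteq\sum_in_ih(q_i(t))=\ell_j(\xi).$$
So (\ref{det}) says that $\ell_1\wedge\ldots\wedge\ell_k\neq0$.

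We now apply the version of Mumford's argument given in \cite{V94}. Let $\mathcal{F}$ be the quotient of $\Omega_{\cC^k|C^k}$ by $\Xi^\perp\otimes\mathcal{O}$. It has rank $2k$ and determinant $\det\Xi^*\otimes K_{C^k}$. Let
$$\Phi=pr_1^*\widetilde\omega_1\wedge\ldots\wedge pr_k^*\widetilde\omega_k\in H^0(C^k,\textstyle\bigwedge^k\mathcal{F}).$$
The cycle class, restriction to the fibre and multiplication by $\Phi$ define a linear map
$$\CH^k(\cC^k)\rightarrow H^k(\cC^k,\Omega^k_{\cC^k})\rightarrow H^k(C^k,{\textstyle\bigwedge^k}\mathcal{F})\rightarrow H^k(C^k,\det\mathcal{F})=\det\Xi^*.$$
A section $\sigma$ of $\cC^k\rightarrow S$ with local equations $z_1=\ldots=z_k=0$ has as its class the local cohomology class $dz_1\wedge\ldots\wedge dz_k/(z_1\cdots z_k)$. Taking the residue, we see that it is sent to $\sigma^*\Phi$, up to a nonzero universal constant. The cycle
$$\cD^{\times k}=\sum n_{i_1}\cdots n_{i_k}\,(q_{i_1},\ldots,q_{i_k})$$
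is therefore sent to a nonzero multiple of $\ell_1\wedge\ldots\wedge\ell_k$. This contradicts (\ref{hyp}).
\end{proof}

\begin{rema}\label{blind}{\rm
If $\cD$ involves $s$ sections, then $\delta(\omega)=\eta\omega$ for all $\omega$ vanishing at the $q_i(t)$. The matrix in (\ref{det}) then has rank at most $s$. So for $s<k$, the conclusion of Proposition \ref{schiffer} holds without assuming (\ref{hyp}).}
\end{rema}

\subsection{Construction of a meromorphic form}

\begin{lemm}\label{ranktwo}
Let $E$ be a vector bundle of rank $2$ on a smooth projective curve $C$ over an algebraically closed field, and let $W\subset H^0(C,E)$ have dimension $g\geq2k$. Assume that the evaluation map of $W$ at $k$ points is never surjective. Then there is a line subbundle $M\subset E$ such that $W\cap H^0(C,M)$ has codimension $r\leq k-1$ in $W$.
\end{lemm}

\begin{proof}
Let $r$, with $0\leq r\leq k-1$, be the largest integer such that evaluation at $r$ general points is surjective. For general $\mathbf{x}\in C^r$, the space $W(-\mathbf{x})$ of sections vanishing at these points has dimension $g-2r\geq2$. By maximality of $r$, it generates a subsheaf of rank $1$. Let $M_{\mathbf{x}}$ be its saturation.

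For general $x_0,\ldots,x_r$, the space $W(-x_0-\ldots-x_r)$ has dimension $g-2r-1>0$. It is contained in $W(-\mathbf{x})$ for each $r$-tuple $\mathbf{x}$ extracted from $x_0,\ldots,x_r$, so all these $r$-tuples give the same subbundle. Changing the points one at a time, we conclude that $M=M_{\mathbf{x}}$ does not depend on the general $\mathbf{x}$.

Let $W'=W\cap H^0(C,M)$. For general $\mathbf{x}$ we have $W'(-\mathbf{x})=W(-\mathbf{x})\neq0$. As $M$ has rank $1$, the $r$ general points impose exactly $r$ conditions on $W'$. Hence $\dim W'=g-r$.
\end{proof}

\begin{prop}\label{lambda}
Assume (\ref{hyp}) and $g\geq2k$. After shrinking $S$, there exist an integer $r\leq k-1$, an effective combination of sections $\cB$ of degree at most $r$, a section $\lambda$ of $K_{\cC/S}(\cB)$, and a subbundle $\mathcal{W}\subset\pi_*K_{\cC/S}(-\cB)$ of rank $g-r$, such that
$$\delta(\omega)=\lambda\omega\quad\text{for all }\omega\in\mathcal{W}.$$
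\end{prop}

\begin{proof}
It suffices to construct these data on the geometric generic fibre $C$. The conclusion of Proposition \ref{schiffer} is a closed condition satisfied at all closed points of $\cC^k$, so it holds for $C$. Apply Lemma \ref{ranktwo} to $E=K\oplus2K$ and to the graph of $\delta$. We get a subspace $W'\subset H^0(C,K)$ of codimension $r\leq k-1$ such that the rational $1$-form $\lambda=\delta(\omega)/\omega$ is the same for all nonzero $\omega\in W'$.

Let $B$ be the divisor of poles of $\lambda$. Since $\lambda\omega$ is regular for $\omega\in W'$, we have $W'\subset H^0(C,K-B)$, and so $h^1(B)\geq g-r>g/2$. By the Brill--Noether theorem \cite{GH}, $h^0(B)h^1(B)\leq g$. Thus $h^0(B)=1$, and Riemann--Roch gives $\deg B=g-h^1(B)\leq r$.
\end{proof}

\section{Proof of Theorem \ref{support}}\label{secper}

\subsection{Periods of meromorphic forms}

Let $\cC\rightarrow S$ be a generic family, $\Sigma$ a nonempty union of disjoint sections, and $U_t=C_t\setminus\Sigma$. Let $R$ be the $\Q$-vector space of combinations of degree $0$ of these sections, and let $N\subset R$ consist of those having a nonzero multiple which is principal on every fibre. With a suitable normalization of residues, we have exact sequences
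$$0\rightarrow H^1(C_t,\Q)\rightarrow H^1(U_t,\Q)\stackrel{\Res}{\longrightarrow}R\rightarrow0.$$
An algebraic relative $1$-form $\zeta$ on $\cC\setminus\Sigma$, with poles of any order along $\Sigma$, defines an algebraic section $[\zeta]$ of the de Rham bundle with fibres $H^1(U_t,\C)$. We denote by $\nabla$ the Gauss--Manin connection.

\begin{prop}\label{periods}
If $\nabla[\zeta]:T_{S,t}\rightarrow H^1(U_t,\C)$ has rank less than $2g$ for general $t$, then $\Res\,\zeta_t\in N\otimes\C$ for very general $t$.
\end{prop}

We need two lemmas. Replacing $S$ by an open subset, we can assume that $N$ is spanned by divisors of invertible functions $f$ on $\cC\setminus\Sigma$. The classes $[d\log f]/2\pi i$ are integral, hence flat. Fix a very general point $t_0\in S$. The Mumford--Tate group of $H:=H^1(C_{t_0},\Q)$ is then ${\rm GSp}(H)$, and no element of $R\setminus N$ is torsion on $C_{t_0}$.

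Let $G$ be the algebraic group of automorphisms of $H^1(U_{t_0},\Q)$ which preserve $H$ and its intersection form, act trivially on $R$, and fix the classes $[d\log f]$. Putting $Q=R/N$, we have
$$G\cong\Sp(H)\ltimes\Hom(Q,H).$$
This group contains the monodromy group. It is connected, and its Lie algebra satisfies $[\mathfrak{g},\mathfrak{g}]=\mathfrak{g}$.

\begin{lemm}\label{monodromy}
Let $Z\subset S$ be an irreducible subvariety of positive dimension containing $t_0$. Then the monodromy group of $Z_{reg}$ is Zariski dense in $G$.
\end{lemm}

\begin{proof}
We may work on a desingularization of $Z$, with a base point above $t_0$. Let $G_Z\subset G$ be the Zariski closure of the monodromy group. By \cite[Theorem 1]{And}, the identity component of its image in $\Sp(H)$ is normal in the derived group of the generic Mumford--Tate group, which is $\Sp(H)$. It is not trivial, since otherwise the Hodge structure $H^1(C_t)$ would be locally constant on $Z$, contradicting the Torelli theorem. So $G_Z$ maps onto $\Sp(H)$.

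It follows that $G_Z\cap\Hom(Q,H)$ is a subspace stable under $\Sp(H)$, hence is equal to $\Hom(Q/Q',H)$ for a subspace $Q'\subset Q$. Suppose that some $\beta\in R\setminus N$ has its image in $Q'$. Then $G_Z$ acts on $\Res^{-1}(\Q\beta)$ through $\Sp(H)$. The invariants in $\Res^{-1}(\Q\beta)$ thus form a line complementary to $H$. By the theorem of the fixed part \cite{SZ}, this line is a mixed Hodge substructure. The extension of mixed Hodge structures $\Res^{-1}(\Q\beta)$ therefore splits. Its class is the Abel--Jacobi class of $\beta$, so $\beta$ is torsion on $C_{t_0}$, a contradiction. Hence $Q'=0$ and $G_Z=G$.
\end{proof}

From now on $G$ is considered as a complex group. Let $P\rightarrow S$ be the algebraic principal $G$-bundle whose fibre at $t$ consists of the isomorphisms $e:H^1(U_{t_0},\C)\rightarrow H^1(U_t,\C)$ compatible with the residues, the intersection forms and the classes $[d\log f]$. It carries a flat algebraic connection induced by $\nabla$. The next lemma is a case of the Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}. We include their argument, which is short in this case.

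\begin{lemm}\label{AS}
Let $\mathcal{L}$ be a connected complex submanifold of positive dimension of a horizontal leaf of $P$, containing a point above $t_0$. Then its Zariski closure $V\subset P$ satisfies
$$\dim V\geq\dim\mathcal{L}+\dim G.$$
\end{lemm}

\begin{proof}
Let $\vartheta$ be the $\mathfrak{g}$-valued connection form. In a local flat trivialization, with projection $\gamma$ to $G$, we have $\vartheta=\gamma^{-1}d\gamma$. Let $Z$ be the closure of the image of $V$ in $S$. Let $V^0\subset V$ be a smooth dense Zariski open subset, mapping to $Z_{reg}$, on which $\vartheta$ has constant rank.

Locally, $\gamma$ is a submersion from $V^0$ onto a submanifold of $G$, so the subspace $\vartheta(T_{V,y})\subset\mathfrak{g}$ depends locally only on $\gamma(y)$. It is thus constant on a nonempty open subset of $\mathcal{L}\cap V^0$. Such a subset is Zariski dense in $V^0$ and $\vartheta$ is algebraic, so $\vartheta(T_{V,y})$ is a fixed subspace $\mathfrak{h}$ for all $y\in V^0$. The equation $d\vartheta=-\frac12[\vartheta,\vartheta]$ shows that $\mathfrak{h}$ is a Lie subalgebra.

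The pull-back of $P$ to $V^0$ has a tautological section, in which the connection form takes values in $\mathfrak{h}$. Its monodromy is therefore contained in the connected Lie subgroup with Lie algebra $\mathfrak{h}$. The image of $\pi_1(V^0)$ has finite index in $\pi_1(Z_{reg})$, so this subgroup is Zariski dense in $G$ by Lemma \ref{monodromy}. A Lie subalgebra and its algebraic hull have the same derived algebra \cite[Corollary 7.9]{Bor}, hence $\mathfrak{h}\supset[\mathfrak{g},\mathfrak{g}]=\mathfrak{g}$. Thus $\vartheta$ has rank $\dim G$ on $V^0$. As it vanishes on $\mathcal{L}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{periods}]
Parallel transport turns $[\zeta]$ into a holomorphic map from a neighbourhood of $t_0$ to $H^1(U_{t_0},\C)$, with differential $\nabla[\zeta]$. We can assume that it has constant rank $\rho<2g$. Let $c=[\zeta_{t_0}]$. The fibre over $c$ is a germ of submanifold of dimension $3g-3-\rho>0$. Its horizontal lift $\mathcal{L}$ through the identity of $P_{t_0}$ is contained in the algebraic set
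$$V'=\{(t,e)\in P,\ e(c)=[\zeta_t]\}.$$
The nonempty fibres of $V'\rightarrow S$ are cosets of the stabilizer of $c$. By Lemma \ref{AS},
$$\dim S-\rho+\dim G\leq\dim V'\leq\dim S+\dim G-\dim(G\cdot c),$$
that is, $\dim(G\cdot c)\leq\rho<2g$. If $\Res\,c$ were not in $N\otimes\C$, the orbit $G\cdot c$ would contain $c+H\otimes\C$, which has dimension $2g$.
\end{proof}

\subsection{End of the proof}

We prove statement (a) of Lemma \ref{reduction}. Let $r,\cB,\lambda,\mathcal{W}$ be as in Proposition \ref{lambda}. After shrinking $S$, we can take for $\Sigma$ a union of disjoint sections containing the supports of $\cD$ and $\cB$. Put
$$\zeta:=\eta-\lambda.$$
Fix $t\in S$ and write $C,U,B$ for the fibres at $t$. To $\omega\in H^0(C,K)$ we associate the closed form with compact support in $U$
$$\omega_c=\omega-\sum_{q\in\Sigma_t}d(\chi_qF_q),$$
where $F_q$ is the local primitive of $\omega$ vanishing at $q$, and $\chi_q$ is a cut-off function equal to $1$ near $q$. Integration against $\omega_c$ is a linear form on $H^1(U,\C)$, whose restriction to $H^1(C,\C)$ is the cup-product with $\omega$.

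\begin{lemm}\label{derivative}
For $\xi\in T_{S,t}$ and $\omega\in\mathcal{W}_t$, one has $\int_U\nabla_\xi[\zeta]\wedge\omega_c=0$.
\end{lemm}

\begin{proof}
Let $v$ be as in Section \ref{secschiffer}. In local holomorphic coordinates, write $v=\partial/\partial\tau+a\,\partial/\partial z$ and $\zeta=f\,dz$. The forms $f(dz-a\,d\tau)$ glue to an extension of $\zeta$ to the total space. Contracting its differential with $v$, we find that $\nabla_\xi[\zeta]$ is represented on $U$ by
$$\alpha=\frac{\partial f}{\partial\tau}\,dz+d(fa).$$
The $(0,1)$-part of $\alpha$ is $\zeta(\overline\partial v)$. Since $\omega$ vanishes on $B$, the quadratic differential $\lambda\omega$ is regular, and (\ref{KS}) gives
$$\int_U\alpha\wedge\omega\doteq\langle\Pi(\eta\omega-\lambda\omega),\xi\rangle=\langle\delta(\omega)-\lambda\omega,\xi\rangle=0.$$
Let $q\in\Sigma_t$ have multiplicity $b_q\geq0$ in $B$. We may assume that $a=0$ on the support of $\chi_q$, in the coordinates chosen near $q$. There $\alpha=(\partial f/\partial\tau)dz$ has a pole of order at most $b_q+1$, while $F_q$ vanishes to order at least $b_q+1$. Therefore
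$$\int_U\alpha\wedge d(\chi_qF_q)\doteq\Res_q(F_q\alpha)=0.\qedhere$$
\end{proof}

The residues of $\zeta$ along the sections not in $\cB$ are constant. So the image of $\nabla[\zeta]$ lies in the subspace of $H^1(U,\C)$ formed by the classes with no residue outside $B$. This subspace contains $H^1(C,\C)$ and has dimension at most $2g+r$. Lemma \ref{derivative} imposes on it $g-r$ linear conditions, which are independent since they are already so on $H^1(C,\C)$. Hence
$${\rm rank}\,\nabla[\zeta]\leq g+2r\leq g+2k-2<2g.$$

Let $R_\cB\subset R$ be the subspace of combinations of the sections appearing in $\cB$. By Proposition \ref{periods}, $\cD-\Res\,\lambda_t\in N\otimes\C$ for very general $t$, so that $\cD\in(N+R_\cB)\otimes\C$. Since $\cD$ is a rational vector, $\cD\in N+R_\cB$. As $\cB$ involves at most $k-1$ sections, this proves (a), and Theorem \ref{support}. \qed

\section{Proof of Theorem \ref{few}}\label{secfew}

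In this section, $\cC\rightarrow S$ is a generic family and $\cD=\sum_{i=1}^sn_iq_i$ is a relative divisor of degree $0$ which is not torsion. We assume that $g\geq k+6s+2$, and we show that (\ref{hyp}) cannot hold. Moduli spaces are considered as stacks, and cohomology has rational coefficients.

Let $\cC_g^s$ be the $s$-th fibre power of the universal curve over $\cM_g$. Let $T\subset\cC_g^s$ be the closure of the image of $(q_1,\ldots,q_s):S\rightarrow\cC_g^s$. It is irreducible of codimension $s$, and it is proper and generically finite over $\cM_g$. We will study its class
$$[T]\in H^{2s}(\cC_g^s).$$

We denote by $\vec{\cM}_{h,m}$ the moduli space of smooth curves of genus $h$ with $m+1$ distinct marked points and a nonzero tangent vector at the last one. It is a manifold, and a classifying space for the mapping class group with $m$ marked points and one boundary component. We use the following known result.

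\begin{theo}\label{stable}
Let $s\geq1$ and $h\geq3s+1$. In degrees at most $2s$, the cohomology rings of $\cM_{h,m}$ and of $\vec{\cM}_{h,m}$ both coincide with the polynomial ring
$$\Q[\kappa_1,\kappa_2,\ldots,\psi_1,\ldots,\psi_m],$$
where $\kappa_j$, of degree $2j$, is pulled back from $\cM_h$, and $\psi_i$ has degree $2$.
\end{theo}

This combines Harer's stability theorem \cite{Har}, in the range of degrees at most $(2h-2)/3$ (see \cite{Wahl}), with the Madsen--Weiss theorem \cite{MW}. Marked points are obtained from boundary components by the Leray--Hirsch theorem, with no loss in the range, as in \cite[Section 2]{Loo}.

\subsection{The class of $T$}

The space $\cC_g^s$ is stratified by the partitions $\mathcal{P}$ of $\{1,\ldots,s\}$, which record the coincidences among the points. The stratum $\cM_\mathcal{P}$ is isomorphic to $\cM_{g,m}$, where $m$ is the number of blocks of $\mathcal{P}$. For a subset $I\subset\{1,\ldots,s\}$, put $n_I=\sum_{i\in I}n_i$. Let $Z_0$ be the union of the strata such that $n_I=0$ for all blocks $I$. This is the closed subset where the divisor $\sum n_ip_i$ is equal to zero.

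\begin{lemm}\label{height}
The restriction of $[T]$ to $\cC_g^s\setminus Z_0$ is nonzero.
\end{lemm}

\begin{proof}
Let $\Theta$ be a symmetric relatively ample line bundle on the universal Jacobian, trivial along the zero section. Let $\theta\in H^2(\cC_g^s)$ be the pull-back of $c_1(\Theta)$ by $(p_i)\mapsto\sum n_ip_i$. Its restriction to $Z_0$ vanishes.

The fibres of $T\rightarrow\cM_g$ are finite outside a closed subset of $\cM_g$ of codimension at least $2$. Choose a very general $t\in S$, so that $J(C_t)$ is simple and $\cD_t$ is not torsion. As $g\geq3$, the boundary of the Satake compactification of $\cM_g$ has codimension at least $2$. Taking a complete intersection curve in a level cover, we obtain a smooth projective curve $\Gamma$ and a nonconstant map $\Gamma\rightarrow\cM_g$, passing through $[C_t]$, over which $T$ is finite.

Let $X=\cC_g^s\times_{\cM_g}\Gamma$, a smooth projective variety of dimension $s+1$. The class $[T]_{|X}$ is that of an effective $1$-cycle, all of whose components dominate $\Gamma$. One of them contains $(q_1(t),\ldots,q_s(t))$. The normalization of each component carries a section of the pulled-back Jacobian fibration, and the degree of $\theta$ on the component is the canonical height of this section. This fibration has no constant part, since its generic fibre is geometrically simple and it is not isotrivial. So the height is nonnegative, and it vanishes only for torsion sections \cite[Chapter 6]{Lang}. Hence
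$$\theta\cdot[T]_{|X}>0.$$
If $[T]$ vanished outside $Z_0$, the Poincar\'e dual of $[T]_{|X}$ would come from the homology of the inverse image of $Z_0$ in $X$, and this number would be zero.
\end{proof}

\begin{lemm}\label{stratum}
There is a partition $\mathcal{P}$, having a block $I$ with $n_I\neq0$, such that the restriction of $[T]$ to $\cM_\mathcal{P}$ is nonzero.
\end{lemm}

\begin{proof}
Among the closed unions of strata outside which $[T]$ vanishes, choose a minimal one $Z$. By Lemma \ref{height}, it is not contained in $Z_0$. So there is a stratum $\cM_\mathcal{P}\not\subset Z_0$ which is open in $Z$. Put $Z'=Z\setminus\cM_\mathcal{P}$, and let $j:\cM_\mathcal{P}\rightarrow\cC_g^s\setminus Z'$ be the inclusion, which is a closed embedding. By the Gysin sequence, the restriction of $[T]$ to $\cC_g^s\setminus Z'$ is of the form $j_*\beta$, and $\beta\neq0$ by minimality of $Z$. The self-intersection formula gives
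$$[T]_{|\cM_\mathcal{P}}=\beta\cdot\prod_{I\in\mathcal{P}}(-\psi_I)^{|I|-1}.$$
This class has degree $2s$, so it is nonzero by Theorem \ref{stable}.
\end{proof}

\subsection{Specialization to a prescribed chain}

Let $\overline{\cC}_g^{\,s}$ be the $s$-th fibre power of the universal stable curve over $\overline{\cM}_g$, and let $\overline T$ be the closure of $T$ in it.

Fix an elliptic curve $E$ and nonzero points $z_1,\ldots,z_k\in E$. Given smooth pointed curves $(C',u')$ and $(C'',u'')$ of positive genus, we form the stable curve
\begin{equation}\label{chain}
X_0=C'\cup E_1\cup\ldots\cup E_k\cup C''.
\end{equation}
Here each $E_j$ is a copy of $E$, the point $u'$ is glued to $0\in E_1$, the point $z_j\in E_j$ is glued to $0\in E_{j+1}$ for $j<k$, and $z_k\in E_k$ is glued to $u''$.

\begin{prop}\label{separation}
There is a subset $I$ with $n_I\neq0$ such that, for any choice of $E$ and of the $z_j$, the closure $\overline T$ contains a point $(X_0;p_1,\ldots,p_s)$, where $X_0$ is of the form (\ref{chain}), $p_i\in C'$ for $i\in I$, and $p_i\in C''$ for $i\notin I$.
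\end{prop}

\begin{proof}
Let $\mathcal{P}$ and $I$ be as in Lemma \ref{stratum}. Identify $\cM_\mathcal{P}$ with $\cM_{g,m}$ in such a way that $I$ corresponds to the first marked point. The inclusion of this stratum extends to a morphism $\iota:\overline{\cM}_{g,m}\rightarrow\overline{\cC}_g^{\,s}$. By Theorem \ref{stable},
$$[T]_{|\cM_{g,m}}=F(\kappa,\psi)$$
for a nonzero polynomial $F$. The same polynomial defines a class $\overline F\in H^{2s}(\overline{\cM}_{g,m})$, the $\kappa_j$ being pulled back from $\overline{\cM}_g$. By construction, $\overline F$ vanishes on $\cM_{g,m}\setminus\iota^{-1}(\overline T)$.

Put $a=3s+1$ and $b=g-k-a$. Our assumption on $g$ says that $b\geq3s+1$. The construction (\ref{chain}), in which $u'$ and $u''$ are the points carrying the tangent vectors, defines a map
$$\mu:Y:=\vec{\cM}_{a,1}\times\vec{\cM}_{b,m-1}\rightarrow\overline{\cM}_{g,m}.$$
We have to show that the image of $\iota\circ\mu$ meets $\overline T$.

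The chain is constant over $Y$, and the tangent lines at $u'$ and $u''$ are trivialized. Hence $\mu^*\kappa_j=\kappa_j'+\kappa_j''$ is the sum of the corresponding classes of the two factors, and $\mu^*\psi_i=\psi_i$. By Theorem \ref{stable} and the K\"unneth formula, there is no relation of degree $2s$ among the $\kappa_j'$, $\kappa_j''$ and $\psi_i$. So
$$\mu^*\overline F=F(\kappa'+\kappa'',\psi)\neq0.$$
Choose a compact polyhedron $Y_0\subset Y$ on which this class is nonzero.

At a point in the image of $\mu$, the boundary of $\overline{\cM}_{g,m}$ consists of $k+1$ smooth transversal branches, one for each node. The normal line to a branch is the tensor product of the two tangent lines at the node. All these normal lines are thus trivial over $Y$. So there is a continuous vector field along $\mu_{|Y_0}$ which is everywhere transverse to each of the branches. Exponentiating it for a Riemannian metric on the orbifold $\overline{\cM}_{g,m}$, we get a homotopy $\mu_\epsilon:Y_0\rightarrow\overline{\cM}_{g,m}$, with $\mu_0=\mu_{|Y_0}$, such that $\mu_\epsilon(Y_0)\subset\cM_{g,m}$ for small $\epsilon>0$.

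Suppose that $\mu(Y_0)$ is disjoint from the closed set $\iota^{-1}(\overline T)$. By compactness, so is $\mu_\epsilon(Y_0)$ for small $\epsilon$. Then $\mu_0^*\overline F=\mu_\epsilon^*\overline F=0$ on $Y_0$, which is a contradiction.
\end{proof}

\subsection{End of the proof}

We choose the $z_j$ so that
\begin{equation}\label{nonzero}
(\{z_1\}-\{0\})\times\ldots\times(\{z_k\}-\{0\})\neq0\ \text{ in }\CH_0(E^k).
\end{equation}
This is possible. Indeed, $k!$ times this cycle is the $k$-th power of the divisor $\sum_jpr_j^*(\{z_j\}-\{0\})$. These divisors fill $\Pic^0(E^k)$, and those with vanishing $k$-th power form a subset of dimension at most $k-1$ by \cite[Theorem 0.8, (i)]{V18}. Note that (\ref{nonzero}) forces $z_j\neq0$.

Let $(X_0;p_1,\ldots,p_s)\in\overline T$ be given by Proposition \ref{separation}. There are a smooth pointed curve $(\Delta,o)$ and a morphism $\Delta\rightarrow\overline T$ which sends $o$ to this point, and whose restriction to $\Delta\setminus\{o\}$ lifts to $S$. Assume that (\ref{hyp}) holds. Pulling back this relation over $\Delta\setminus\{o\}$, and applying the specialization homomorphism \cite[Section 20.3]{Ful}, we get
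$$\Big(\sum_in_ip_i\Big)^{\times k}=0\ \text{ in }\CH_0(X_0^k).$$
Let $r_j:X_0\rightarrow E_j=E$ be the morphism which is the identity on $E_j$ and contracts the other components. It sends $C'$ to $0$ and $C''$ to $z_j$, so that
$$r_{j*}\Big(\sum_in_ip_i\Big)=-n_I(\{z_j\}-\{0\}).$$
Pushing forward by $r_1\times\ldots\times r_k$ and using $n_I\neq0$, we contradict (\ref{nonzero}). This proves statement (b) of Lemma \ref{reduction}, hence Theorem \ref{few}, and completes the proof of Theorem \ref{main}. \qed

\section{Further discussion}

Voisin conjectures in \cite[Remark 1.5]{V26} that $g\geq2k$ is sufficient for the analogue of Theorem \ref{main} on very general abelian varieties. It seems reasonable to expect the same for Jacobians.

\begin{conj}\label{conj}
On a very general Jacobian of genus $g\geq2k$, a divisor $D\in\Pic^0(J)$ with $D^k=0$ is torsion.
\end{conj}

Theorem \ref{main} proves this for $k=2$, but for $k\geq3$ only in the range $g\geq7k-4$. By Theorems \ref{support} and \ref{few}, what remains is the case of divisors supported on $s$ points, with $(g-k-2)/6<s\leq k-1$. The loss comes entirely from the genus of the two components $C'$ and $C''$ in Proposition \ref{separation}.

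Our arguments concern the powers of one divisor, and we do not know the answer to the following question.

\begin{question}
On a very general Jacobian of genus $g\geq2k$, is every product of $k$ non-torsion elements of $\Pic^0(J)$ nonzero in $\CH^k(J)$?
\end{question}

The Fourier transform and Newton's identities show that an equality $\sum_{i=1}^k\{x_i\}=\sum_{i=1}^k\{y_i\}$ in $\CH_0(J)$ implies $\prod_j(D_{x_1}-D_{y_j})=0$. A positive answer would thus show that two effective zero-cycles of degree at most $g/2$ have the same class only if their points agree up to order and torsion. As $C$ carries a pencil of degree $\lfloor(g+3)/2\rfloor$, this would be essentially the best possible statement.

\end{document}
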